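\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Gm}{\mathbb{G}_m}

\title{Infinite genus of the irreducible components of the eigencurve.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every irreducible component of the Coleman--Mazur eigencurve which has infinite degree over the weight space has infinite genus. This holds for all primes and all tame levels, with no condition on the residual representation, and answers a question of Coleman and Mazur. More precisely, the part of slope less than $h$ of the normalization of such a component contains at least $h^{1-o(1)}$ disjoint loops in the sense of Berkovich. The main tool is a Green formula which compares the Fredholm series of $U_p$ with the ghost series of Bergdall and Pollack.
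\end{abstract}

\maketitle
\pagestyle{plain}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}
\subsection{Introduction}
Let $p$ be a prime and let $N\geq1$ be prime to $p$. The eigencurve $\mathcal{C}_N$ of Coleman--Mazur \cite{CM98} and Buzzard \cite{Bu07} is a rigid analytic curve over the weight space whose points are the overconvergent eigenforms of tame level $N$ and finite slope. The introduction of \cite{CM98} lists several questions on its global geometry. Diao--Liu \cite{DL16} proved that $\mathcal{C}_N$ satisfies the valuative criterion of properness over the weight space, and Hattori--Newton \cite{HN17} deduced that the components of finite degree are finite over it. The structure near the boundary of the weight space (the halo conjecture) was obtained by Liu--Wan--Xiao \cite{LWX17} for definite quaternion algebras and by Diao--Yao \cite{DY23} for $\mathcal{C}_N$. This article treats the question of the genus.

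For a smooth Berkovich curve $X$ over $\Cp$, the genus is
$$g(X):=\dim_{\Q}\mathrm{H}_1(X,\Q)+\sum_x g_x\in\Z_{\geq0}\cup\{\infty\},$$
where $x$ runs over the points of type $2$ and $g_x$ is the genus of the residue curve at $x$. It is the usual genus when $X$ is projective, and it does not increase on passing to an open subset. By a \emph{loop} we mean a subset homeomorphic to a circle. Disjoint loops lie in the skeleton and define independent classes in $\mathrm{H}_1$ (see \cite[Chapter 4]{Ber90}, \cite{BPR13}).

\begin{question}[Coleman--Mazur]
Does the eigencurve have irreducible components of infinite genus?
\end{question}

Our main theorem is the following.

\begin{thm}\label{main}$(\mathrm{Theorem}\ \ref{loops})$
Let $p$ and $N$ be arbitrary. Let $C$ be an irreducible component of $\mathcal{C}_N$ of infinite degree over the weight space, and let $Z$ be the normalization of an irreducible component of $C_{\Cp}$. For every $\varepsilon>0$ and every sufficiently large $h$, the locus of slope $<h$ in $Z$ contains at least $h^{1-\varepsilon}$ pairwise disjoint loops. In particular $g(Z)=\infty$, and $Z$ is not isomorphic to an open subset of an algebraic curve.
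\end{thm}

As explained in \cite{HN17}, Theorem 1.1 of that article and the halo conjecture imply that every component of finite degree is ordinary. Hence we obtain the following corollary, which is the only place where \cite{DY23} is used.

\begin{corollary}
Every non-ordinary irreducible component of $\mathcal{C}_N$ has infinite genus.
\end{corollary}

\begin{rem}
The closest earlier work concerns the ghost conjecture of Bergdall--Pollack \cite{BP19}. Liu--Truong--Xiao--Zhao \cite{LTXZ23} proved it for $p\geq11$ and for absolutely irreducible residual representations which are reducible and very generic at $p$. Under these hypotheses they determined the Newton polygons of each non-ordinary component of the spectral curve, and showed that there are finitely many components. Wang \cite{Wang26} treats several non-generic cases. We know of no earlier statement on the genus. We do not use these theorems, and our result includes $p=2,3$ and the residual representations which are irreducible at $p$. We do borrow three ideas from \cite{BP19}, \cite{LTXZ22} and \cite{LTXZ23}: the ghost polynomials, their duality, and the fact that $p$-new forms force determinants to vanish to high order.
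\end{rem}

\begin{rem}
The loops arise as follows. As the weight approaches an integer $k$, the slopes between $k/(p+1)$ and $pk/(p+1)$ are expected to move to the slope $(k-2)/2$ of the $p$-new forms. By the minimum principle, a sheet of $Z$ can move downwards over a disc only if it is connected over this disc to a lower sheet. There are many such $k$ and few sheets, so the connections must close up.

The difficulty is that a given component may a priori carry a very sparse set of slopes, about which the distribution of all slopes says nothing. We therefore construct explicit curves in $W\times\Gm$, called barriers, which move in the expected way, and prove that the whole spectral curve meets them rarely (Theorem \ref{few}). The barriers then constrain every component. We do not claim that the exponent in Theorem \ref{main} is optimal.
\end{rem}

\subsection{Structure of the paper}
In \S2 we isolate three properties of a Fredholm series, verify them for a series which vanishes on the eigencurve, and derive first estimates. In \S3 we define the barriers and bound their intersections with the spectral curve. In \S4 we construct the loops. Two elementary calculations with the ghost polynomials are placed in the appendix.

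\subsection{Notation}
Analytic spaces are Berkovich spaces over $\Cp$ unless stated otherwise. We normalize $v(p)=1$ and fix an isomorphism $\mathbb{C}\simeq\Cp$. Put
$$(q,d_0,r_0):=(p,\,p-1,\,1)\ \text{ if } p>2,\qquad (q,d_0,r_0):=(4,2,3)\ \text{ if } p=2.$$
Fix $y_0\in\Z$. Let $W$ be the component of the space of continuous characters $\kappa$ of $\Z_p^\times$ which contains $z\mapsto z^{y_0-1}$. It is the open unit disc with coordinate $w=\kappa(\exp q)-1$. Put $Y:=\{y\in y_0+d_0\Z\mid y\geq2\}$. For $y\in Y$ let $w_y\in W$ be the character $z^{y-1}$. We normalize the weight map so that $w_y$ corresponds to modular forms of weight $k=y+1$. We have
$$v(w_y-w_{y'})=v(q)+v(y-y')\geq r_0 .$$
Put $\sigma_y:=(y-1)/2$.

For $a\in W(\Cp)$ and $r>0$, let $D[a,r]$ and $D(a,r)$ be the discs $v(w-a)\geq r$ and $v(w-a)>r$. We call $r$ their depth. Let $x(a,r)$ be the Gauss point of $D[a,r]$, and write $v_x$ for the valuation at a point $x$. For an analytic function $f$ on $W$, the function $r\mapsto v_{x(a,r)}(f)$ is concave and non-decreasing.

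Let $\Xi\subset W(\Q_p)$ be the closure of $\{w_y\}_{y\in Y}$, with the probability measure coming from the Haar measure on $y_0+d_0\Z_p$. For $a\in\Xi$ and an integer $r\geq r_0$, the condition $w_y\in D[a,r]$ defines one class of $y$ modulo $d_0p^{r-r_0}$, and $\Xi\cap D[a,r]$ has measure $p^{r_0-r}$. The disc $\mathcal{D}:=D[a,r_0]$ and its Gauss point $x_0$ do not depend on $a\in\Xi$.

Implied constants may depend on $p$, on the Fredholm series under consideration and on parameters declared to be fixed. Zeros are counted with multiplicity.

\section{Fredholm series of modular type}

\subsection{Definition}
A Fredholm series is an analytic function $F=\sum_{i\geq0}F_i(w)T^i$ on $W\times\mathbb{A}^1$ with $F_0=1$ and $F_i\in\Z_p[[w]]$. Its slopes at $x\in W$ are the numbers $-v(T)\geq0$, where $T$ runs over the zeros of $F(x,T)$. For $s\in\mathbb{R}$ put
\begin{equation}\label{u}
u(x,s):=\min_i\bigl(v_x(F_i)-is\bigr)=\sum_{\sigma\text{ slope at }x}\min(0,\sigma-s).
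\end{equation}
The function $r\mapsto u(x(a,r),s)$ is concave and non-decreasing.

\begin{defn}\label{type}
Let $t$ be a positive even integer and put $\rho:=(p+1)t$. We say that $F$ is \emph{of modular type with multiplicity $t$} if the following hold for all $y\in Y$.
\begin{itemize}
\item[(i)] For every integer $r>r_0$ and every $x\in D[w_y,r]$,
$$v_x(F_i)\geq(1-p^{r_0-r})\Bigl(\frac{i^2}{2\rho}-\frac i2\Bigr)\qquad(i\geq0).$$
\item[(ii)] Among the slopes at $w_y$ there are $\rho y+O(1)$ whose average is at most $y/2$.
\item[(iii)] As a function of two variables, $F$ vanishes to order at least $(p-1)ty/2$ at each of the two points $(w_y,\pm p^{-\sigma_y})$.
\end{itemize}
\end{defn}

\subsection{Partial modular symbols}
We construct such a series from partial modular symbols (see \cite{DD06}, \cite{BD15}). The estimate (i) is a bound by a Hodge polygon, in the manner of \cite{Wan98}.

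\begin{prop}\label{exist}
Let $N\geq5$ be prime to $p$ and put $\Gamma:=\Gamma_1(N)\cap\Gamma_0(p)$. There is a Fredholm series $F$ of modular type such that
$$F(w_y,\pm\chi(p)^{1/2}\alpha^{-1})=0$$
whenever $y\in Y$ and $S_{y+1}(\Gamma)$ contains a $U_p$-eigenform with eigenvalue $\alpha$ and nebentypus $\chi$ modulo $N$.
\end{prop}

\begin{proof}
Put $t_0:=[\mathrm{SL}_2(\Z):\Gamma_1(N)]/12$ and $t:=2t_0$. The groups $\Gamma_1(N)$ and $\Gamma$ are free of ranks $t_0+1$ and $(p+1)t_0+1$. All their cusps are regular, and $\Gamma$ has twice as many cusps as $\Gamma_1(N)$.

Let $\Delta$ be the group of divisors of degree zero on $\Gamma_0(Np)\cdot\infty\subset\mathbb{P}^1(\Q)$. This set is stable under $\beta_b:=\left(\begin{smallmatrix}1&b\\0&p\end{smallmatrix}\right)$, and it does not contain the cusp $0$. Hence $\Gamma$ is the free product of a free group and of the stabilizers of suitable representatives of the $\Gamma$-orbits in this set. The corresponding Bass--Serre tree has vertex set $\Gamma_0(Np)\cdot\infty$, and $\Gamma$ acts freely on its edges with $(p+1)t_0$ orbits. The boundary map identifies its $1$-chains with $\Delta$. Thus $\Delta$ is a free $\Z[\Gamma]$-module of rank $\rho/2$.

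For the universal character $\kappa$ of an affinoid of $W$, let $A_\kappa$ be the Banach module of functions on $\Z_p$ which are analytic on the cosets of $p^m\Z_p$, with $m$ large. The matrices $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{M}_2(\Z_p)$ with $p\nmid a$, $p\mid c$ and $\det\gamma\neq0$ act on the left by
$$(\gamma f)(z)=\kappa(a+cz)f\Bigl(\frac{b+dz}{a+cz}\Bigr).$$
Put $M_\kappa:=(\Delta\otimes A_\kappa)_\Gamma\simeq A_\kappa^{\rho/2}$. It carries the compact operator $U:=\sum_{b=0}^{p-1}\beta_b$ and the diamond operator $\langle p\rangle$ at $N$, which is given by an element of $\Gamma_0(Np)$. Define $\widetilde U$ on $M_\kappa^{2}$ by $\widetilde U(f,g):=(Ug,U\langle p\rangle^{-1}f)$, and put
$$F:=\det(1-T\widetilde U)=\det(1-T^2U^2\langle p\rangle^{-1}).$$
Since $U$ improves the radius of analyticity, this determinant does not depend on $m$ and glues over $W$, as in \cite{Bu07}. Its coefficients are defined over $\Q_p$ and bounded by $1$, so they lie in $\Z_p[[w]]$.

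We verify (i). Put $j_0:=r-r_0$. On $D[w_y,r]$ we have $\kappa(z)=z^{y-1}\exp(e\log z)$ with $v(e)\geq j_0$. Moreover
$$v\binom ej\geq\sum_{l=1}^j\bigl(\min(j_0,v(l))-v(l)\bigr)=-\sum_{l>j_0}\Bigl\lfloor\frac j{p^l}\Bigr\rfloor\geq-jp^{-j_0}.$$
So the coefficient of $z^j$ in $\kappa(a+cz)$ has valuation at least $j(1-p^{-j_0})$, and we may take $m=0$. The operator $\widetilde U$ is a $\rho\times\rho$ matrix whose entries are $\Z$-linear combinations of matrices $\gamma$ with $p\mid c$ and $p\mid d$. For these, $(b+dz)/(a+cz)\in\Z_p[[pz]]$. Hence, in the basis of monomials, the $\rho$ rows of $\widetilde U$ which belong to $z^j$ have valuation at least $j(1-p^{-j_0})$. Now (i) follows from $\sum_{l<i}\lfloor l/\rho\rfloor\geq i^2/(2\rho)-i/2$.

Next let $\kappa=w_y$ and $k=y+1$. The polynomials $P$ of degree at most $k-2$ define a finite dimensional subspace $M^{\mathrm{cl}}\subset M_\kappa$ stable under $U$ and $\langle p\rangle$. A cusp form $f$ gives the functional $\delta\otimes P\mapsto\int_\delta f(\tau)P(-\tau)\,d\tau$ on it. By the Eichler--Shimura theorem we obtain an injection
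$$S_k(\Gamma)\oplus\overline{S_k(\Gamma)}\hookrightarrow(M^{\mathrm{cl}})^\vee$$
compatible with $U$ and $\langle p\rangle$. This proves the asserted vanishing of $F$.

If $\Gamma_1(N)$ has $c_1$ cusps, the source has dimension $(p+1)t_0y-2c_1$ and its $p$-old part has dimension $2(t_0y-c_1)$. So its $p$-new part has dimension $(p-1)t_0y$. On the old part the slopes occur in pairs with sum $y$. On the new part $U^2\langle p\rangle^{-1}=p^{y-1}$ by \cite[Theorem 4.6.17]{Mi89}. This gives (ii).

It also shows that $1-T\widetilde U$ has a kernel of dimension at least $(p-1)t_0y$ at each point $(w_y,\pm p^{-\sigma_y})$. Choose an orthonormal basis which starts with a basis of this kernel. Then at least $(p-1)t_0y$ columns of $1-T\widetilde U$ vanish at the point, and (iii) follows.
\end{proof}

\subsection{First estimates}
From now on, $F$ is any Fredholm series of modular type with multiplicity $t$.

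\begin{lemma}\label{weyl}
Fix $B\geq1$. Let $n$ be large, and let $x=x(a,r)$ with $a\in\Xi$ and $|r-\log_pn|\leq B$. For $n/B\leq s\leq Bn$ we have
$$-O(n)\leq u(x,s)+\rho s^2/2\leq O(n^{7/5}),$$
and every index $i$ which attains the minimum in \eqref{u} satisfies $i=\rho s+O(n^{7/10})$.
\end{lemma}

\begin{proof}
Minimizing the quadratic polynomial given by (i), we obtain
\begin{equation}\label{hodge}
u(x(a,r'),s)\geq-\rho s^2/2-O(s+s^2p^{-r'})\qquad(r'\geq r_0+1,\ s\geq1).
\end{equation}
This gives the lower bound.

Put $r_1:=\lfloor\frac23\log_pn\rfloor$, and choose $y\in Y$ with $w_y\in D[a,r_1]$ and $y-s=O(n^{2/3})$. By (ii),
$$u(x(a,r_1),s)\leq u(w_y,s)\leq(\rho y+O(1))(y/2-s)=-\rho s^2/2+O(n^{4/3}).$$
Compare this with \eqref{hodge} for $r'=r_1-1$. The concave function $r'\mapsto u(x(a,r'),s)$ then has derivative $O(n^{4/3})$ for $r'>r_1$. Thus $u(x,s)+\rho s^2/2\leq O(n^{4/3}\log n)$.

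Finally, a minimizing index satisfies $u(x,s\pm l)\leq u(x,s)\mp il$. Take $l=n^{7/10}$ and apply the first assertion with $2B$ in place of $B$.
\end{proof}

For $y\in Y$ write $F=\sum_{i,j}b_{i,j}T^i(w-w_y)^j$, so that
$$u(x(w_y,r),s)=\min_{i,j}\bigl(v(b_{i,j})+jr-is\bigr).$$
Let $A(y,r)$ be the finite set of pairs $(i,j)$ which attain this minimum for $s=\sigma_y$.

\begin{lemma}\label{rows}
Suppose that $j$ occurs in $A(y,r)$. Let $i_-$ and $i_+$ be the least and the greatest $i$ with $(i,j)\in A(y,r)$. Then $2j+i_+-i_-\geq(p-1)ty$.
\end{lemma}

\begin{proof}
The entire function $\sum_ib_{i,j}T^i$ has exactly $i_+-i_-$ zeros of valuation $-\sigma_y$. By (iii) it vanishes to order at least $(p-1)ty/2-j$ at both points $\pm p^{-\sigma_y}$.
\end{proof}

\section{Barriers}
In this section we define a sequence of curves in $W\times\Gm$ and show that $F$ has few zeros on them. The integer $n$ is always assumed to be large.

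\subsection{Definition of the barriers}
Following the recipe of \cite{BP19}, put
$$m_n(y):=\max\bigl(0,\min(n-y,\,py-n)\bigr),\qquad g_n(w):=\prod_{y\in Y}(w-w_y)^{m_n(y)},$$
and $G_n(x):=v_x(g_n)$. Let $S_n:=\{y\in Y\mid(n-2)/p<y<n+2\}$. On the complement of $\{w_y\}_{y\in S_n}$ we define
\begin{gather*}
\tau_n:=\tfrac14(G_{n+2}-G_{n-2}),\\
V_n:=t\bigl(G_{n-2}-(n-2)\tau_n\bigr)=t\bigl(G_{n+2}-(n+2)\tau_n\bigr),\\
e_n(x):=V_n(x)-u(x,\tau_n(x)).
\end{gather*}

Let $L$ be the completion of $\Cp(\lambda)$ for the Gauss norm. The $n$-th \emph{barrier} is the curve $T^4=\lambda g_{n-2}/g_{n+2}$ over $L$. Its slope is $\tau_n$. Define $F^\flat$ by $F^\flat(w,T^4)=\prod_{\zeta^4=1}F(w,\zeta T)$, and put
$$H_n(w):=F^\flat\bigl(w,\lambda g_{n-2}(w)/g_{n+2}(w)\bigr).$$
This is an analytic function on $W_L\setminus\{w_y\}_{y\in S_n}$. We say that a zero of $H_n$ lies in a subset of $W$ if its image under $W_L\to W$ does.

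By the definition and the multiplicativity of the Gauss norm, the valuation of $H_n$ at the Gauss point of $D[a,r]_L$ is $4u(x,\tau_n(x))$, where $x=x(a,r)$. In particular $H_n\neq0$. The function $V_n$ is a linear combination of the $v_x(w-w_y)$. So the usual formula for the slopes of the valuation of an analytic function shows that $e_n$ is subharmonic outside $\{w_y\}_{y\in S_n}$, and that each zero of $H_n$ contributes $1/4$ to its Laplacian. Here the Laplacian is the sum of the outgoing derivatives; see \cite{BR10} for this formalism.

Fix $B\geq1$ and $a\in\Xi$. Since $\int m_n(y)\,dy=(p-1)^2n^2/(2p(p+1))$, Lemma \ref{sum} of the appendix gives
\begin{align}
G_n(x(a,r))&=\frac{n^2}{2(p+1)}+O(n)&&\text{if }|r-\log_pn|\leq B,\label{G}\\
\tau_n(x(a,r))&=\frac n{p+1}+O(\log n)&&\text{if }\log_pn-B\leq r\leq B\log_pn.\label{tau}
\end{align}

\subsection{Behaviour near the classical weights}
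For $y\in Y$ put $R(y):=\lceil\log_py\rceil+5$ and $x_y:=x(w_y,R(y))$. For distinct $y,y'\in S_n$ we have $v(w_y-w_{y'})<R(y)$. Hence $\tau_n$ and $V_n$ are affine functions of $r$ along the ray $x(w_y,r)$, $r\geq R(y)$. Let $\partial_y$ denote the right derivative along this ray at $x_y$.

For $y\in S_n$ we write $n':=(p+1)y-n$. We call $(n,y)$ \emph{regular} if
$$y+2\leq n\leq py-2\quad\text{and}\quad|n'-n|\geq y^{1/10},$$
and \emph{exceptional} otherwise. If $(n,y)$ is regular, so is $(n',y)$. For each $n$ there are $O(n^{1/10})$ exceptional $y$.

\begin{prop}\label{edge}
Let $y\in S_n$.
\begin{itemize}
\item[(1)] We have $-O(n^{7/5})\leq e_n(x_y)\leq O(n)$.
\item[(2)] If $(n,y)$ is exceptional, then $\partial_ye_n\leq O(n^{4/5})$.
\item[(3)] Let $(n,y)$ be regular. On the ray, $\tau_n$ has derivative $\mathrm{sgn}(n'-n)$. The functions $\tau_n$ and $\tau_{n'}$ take the value $\sigma_y$ at the same depth $r(n,y)=R(y)+\Lambda/2$, where
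$$\Lambda=\Lambda(n,y)=\frac{|n'-n|}{p+1}+O(\log n).$$
Let $\nu$ be the total number of zeros of $H_n$ and $H_{n'}$ in the annulus $R(y)<v(w-w_y)<r(n,y)$. There are $\mu,\mu'\geq0$ with $\mu+\mu'=\nu/4$ such that
\begin{align*}
\partial_ye_n+\mu&\leq\bigl(e_{n'}(x_y)-e_n(x_y)+O(1)\bigr)/\Lambda,\\
\partial_ye_{n'}+\mu'&\leq\bigl(e_n(x_y)-e_{n'}(x_y)+O(1)\bigr)/\Lambda.
\end{align*}
\end{itemize}
\end{prop}

\begin{proof}
(1) By \eqref{G} and \eqref{tau}, at $x_y$ we have
$$V_n+\frac\rho2\tau_n^2=\frac\rho2\Bigl(\tau_n-\frac n{p+1}\Bigr)^2+O(n)=O(n).$$
Now apply Lemma \ref{weyl}.

(2) Write $R=R(y)$ and regard all functions as functions of $r$. Let $\beta\in[-1,1]$ be the derivative of $\tau_n$. The derivative of $V_n$ is $tm_{n-2}(y)-tn\beta+O(1)$. Since $e_n$ is convex, we have $\partial_ye_n\leq e_n(R+1)-e_n(R)$. So it suffices to prove
\begin{equation}\label{incr}
u(R+1,\tau_n(R+1))-u(R,\tau_n(R))\geq tm_{n-2}(y)-tn\beta-O(n^{4/5}).
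\end{equation}
For $R\leq r\leq R+1$ and $s=n/(p+1)+O(n^{1/10})$, Lemma \ref{weyl} shows that the one-sided derivatives of $u(r,s)$ in $s$ are $-tn+O(n^{7/10})$.

If $n<y+2$ or $n>py-2$, then $m_{n-2}(y)=O(1)$, and \eqref{incr} follows because $u$ is non-decreasing in $r$.

Otherwise $\tau_n(r)=\sigma_y+O(n^{1/10})$ on $[R,R+1]$, so that
$$u(r,\tau_n(r))=u(r,\sigma_y)-tn(\tau_n(r)-\sigma_y)+O(n^{4/5}).$$
By Lemmas \ref{weyl} and \ref{rows}, every $(i,j)\in A(y,r)$ has $j\geq(p-1)ty/2-O(n^{7/10})$. The same lower bound then holds for $u(R+1,\sigma_y)-u(R,\sigma_y)$. Since $m_{n-2}(y)\leq(p-1)y/2$, we obtain \eqref{incr}.

(3) We may assume $n<n'$. By the definition of $m_n(y)$, the derivatives of $\tau_n,\tau_{n'},V_n,V_{n'}$ on the ray are $1,-1,-ty,pty$. Lemma \ref{dual}, applied to $n-2$ and $n+2$, gives $\tau_n+\tau_{n'}=2\sigma_y$. Together with \eqref{tau} this proves the assertions on $r(n,y)$. At this depth the same lemma gives
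$$e_{n'}-e_n=V_{n'}-V_n=t\bigl(G_{n'+2}-G_{n-2}-(n'-n+4)\sigma_y\bigr)=O(1).$$

The left derivatives of $u(r,\tau_n(r))$ and $u(r,\tau_{n'}(r))$ at $r(n,y)$ are the maxima of $j-i$ and of $j+i$ over $A(y,r(n,y))$. By Lemma \ref{rows} their sum is at least $(p-1)ty$. Hence the sum of the left derivatives of $e_n$ and $e_{n'}$ at $r(n,y)$ is at most $0$.

Define $f$ on $[0,\Lambda]$ by $f(l):=e_n(R(y)+l)$ for $l\leq\Lambda/2$ and $f(l):=e_{n'}(R(y)+\Lambda-l)+c$ for $l\geq\Lambda/2$, where the constant $c=O(1)$ makes $f$ continuous. We have just shown that $f$ is convex. Each of the $\nu$ zeros increases $f'$ by $1/4$ at some $l\in(0,\Lambda)$. The two inequalities follow, with $\mu=\frac14\sum(1-l/\Lambda)$ and $\mu'=\frac14\sum l/\Lambda$.
\end{proof}

\subsection{The number of zeros on the barriers}
Let $\Omega_n$ be obtained from $\mathcal{D}$ by removing $D[w_y,r(n,y)]$ for each regular $(n,y)$ and $D(w_y,R(y))$ for each exceptional $(n,y)$. Let $\nu_n$ be the number of zeros of $H_n$ in $\Omega_n$.

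\begin{thm}\label{few}
We have $\sum_n\nu_n/n^2<\infty$.
\end{thm}

\begin{proof}
We apply Green's formula to each $e_n$ and sum over $n$, using test functions for which the boundary terms of $(n,y)$ and $(n',y)$ almost cancel. Let $n_0$ be a large constant and let $X$ be a parameter tending to infinity. All implied constants are independent of $X$. Put
$$\phi(n):=n^{-2}-X^{-3}n,\qquad I:=\{n\in\Z\mid n_0\leq n\leq X-\sqrt X\}.$$
The function $\phi$ is convex and decreasing. We have $\phi(n)\geq n^{-5/2}/2$ on $I$, and $\phi(n)\geq n^{-2}/2$ for $n\leq X/2$.

\emph{The test functions.} For $n\in I$ put
$$\gamma_n(y):=(p+1)\frac{\phi(n')-\phi(n)}{|n'-n|}$$
if $(n,y)$ is regular, and $\gamma_n(y):=0$ otherwise. Define $\psi_n(x):=\sum_y\gamma_n(y)v_x(w-w_y)$. As a function of the real variable $y\in[n/p,n]$, the displayed expression has size and total variation $O(n^{-3})$. Its integral is
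$$\int_{n/p}^{pn}\frac{\phi(l)-\phi(n)}{|l-n|}\,dl=\frac{(p-1)^2}p\,\phi(n),$$
as one checks separately for the functions $l$ and $l^{-2}$.

Let $\mathcal{T}_n$ be the finite tree spanned by $x_0$ and the $x_y$, $y\in S_n$. We apply Lemma \ref{sum}, and bound each exceptional term by $O(n^{-3}\log n)$. This gives
\begin{equation}\label{psi}
\psi_n(x_y)=\phi(n)+O(n^{-29/10}\log n),\qquad \psi_n\geq c_2\phi(n)>0\ \text{ on }\mathcal{T}_n,
\end{equation}
with a constant $c_2>0$.

\emph{Green's formula.} Let $\nu_n^0$ be the number of zeros of $H_n$ in $\mathcal{D}\setminus\bigcup_{y\in S_n}D(w_y,R(y))$. Let $\partial_0$ be the derivative at $x_0$ in the direction of the boundary of $W$. The function $\psi_n$ is harmonic outside the points $w_y$, and $\partial_y\psi_n=\gamma_n(y)$. Summation by parts on $\mathcal{T}_n$ therefore gives
$$\tfrac14c_2\phi(n)\nu_n^0\leq\bigl(\psi_n\partial_0e_n-e_n\partial_0\psi_n\bigr)(x_0)+\sum_{y\in S_n}J(n,y),$$
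where
$$J(n,y):=\psi_n(x_y)\,\partial_ye_n-\gamma_n(y)\,e_n(x_y).$$

The term at $x_0$ is at most $0$. Indeed, let $x=x(a,r)$ with $a\in\Xi$ and $0<r\leq r_0$. The values of $\psi_n,\tau_n,V_n$ at $x$ are $r/r_0$ times their values at $x_0$. Since $r\mapsto v_x(F_i)$ is concave and non-negative, we have $v_x(F_i)\geq(r/r_0)v_{x_0}(F_i)$. Hence $e_n(x)\leq(r/r_0)e_n(x_0)$. Thus $\partial_0e_n\leq-e_n(x_0)/r_0$, while $\partial_0\psi_n=-\psi_n(x_0)/r_0$. We conclude that
\begin{equation}\label{green}
\tfrac14c_2\sum_{n\in I}\phi(n)\nu_n^0\leq\sum_{n\in I}\sum_{y\in S_n}J(n,y).
\end{equation}

\emph{The boundary terms.} For a regular pair we abbreviate $E:=e_n(x_y)$ and $E':=e_{n'}(x_y)$. We have
\begin{equation}\label{gam}
\gamma_n(y)\Lambda=\phi(n')-\phi(n)+O(n^{-3}\log n),\qquad\sum_{y:\,(n,y)\text{ regular}}\Lambda(n,y)^{-1}=O(\log n).
\end{equation}
We divide the terms on the right of \eqref{green} into four classes.

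(a) By Proposition \ref{edge} (2), the exceptional pairs contribute at most
$$\sum_nO(n^{1/10}\cdot n^{-2}\cdot n^{4/5})=O(1).$$

(b) The regular pairs with $n'<n_0$ are finite in number, and they contribute $O(1)$.

(c) Let $(n,y)$ be regular with $n,n'\in I$. Write $\psi:=\psi_n(x_y)$ and $\psi':=\psi_{n'}(x_y)$. Since $\gamma_{n'}(y)=-\gamma_n(y)$, Proposition \ref{edge} (3) gives
$$J(n,y)+J(n',y)+\tfrac14\min(\psi,\psi')\,\nu\leq\frac{(E'-E)(\psi-\psi'+\gamma_n(y)\Lambda)+O(n^{-2})}\Lambda.$$
By \eqref{psi}, \eqref{gam} and Proposition \ref{edge} (1), the right side is $O(n^{-3/2}\log n)/\Lambda$. The sum of these errors over all $(n,y)$ is $O(1)$.

(d) Let $(n,y)$ be regular with $n\in I$ and $n'>X-\sqrt X$. Then $n$, $n'$ and $y$ are of the order of $X$, so there are $O(X^2)$ such pairs. The first inequality of Proposition \ref{edge} (3) gives in the same way
$$J(n,y)\leq\frac{\phi(n)E'-\phi(n')E}\Lambda+\frac{O(n^{-3/2}\log n)}\Lambda,$$
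and the errors again have sum $O(1)$. Note that $0\leq(\phi(n)-\phi(n'))/\Lambda=O(X^{-3})$, and that $E,E'\leq O(X)$.

If $n'\geq X$, then $\phi(n)\geq0\geq\phi(n')$, so the main term is at most $O(X^{-2})$. If $n'<X$, we write its numerator as
$$(\phi(n)-\phi(n'))E'+\phi(n')(E'-E).$$
The first summand again contributes at most $O(X^{-2})$. The second is $O(X^{-5/2+7/5})$, and only $O(\sqrt X)$ values of $n'$ occur, so by \eqref{gam} its total contribution is $o(1)$. Hence the class (d) contributes at most $O(1)$.

We move the non-negative terms $\frac14\min(\psi,\psi')\nu$ of (c) to the left side of \eqref{green}. If $pn_0\leq n\leq X/(2p)$, then every regular $(n,y)$ belongs to (c) and satisfies $n'\leq X/2$. So every zero of $H_n$ in $\Omega_n$ is counted with a weight at least a constant times $n^{-2}$. Thus $\sum_{pn_0\leq n\leq X/(2p)}\nu_n/n^2=O(1)$. Let $X\to\infty$.
\end{proof}

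\section{Construction of the loops}
In this section we prove the following theorem and deduce Theorem \ref{main} from it.

\begin{thm}\label{loops}
Let $F$ be a Fredholm series of modular type. Let $Z$ be a connected smooth curve with a finite morphism $(w,T):Z\to W\times\Gm$ such that $F(w,T)=0$. Assume that the fibre $Z_\xi$ is infinite for all but countably many $\xi\in\Xi$. Put $s(z):=-v_z(T)$. Then, for every $\varepsilon>0$ and every sufficiently large $h$, the set $\{z\in Z\mid s(z)<h\}$ contains at least $h^{1-\varepsilon}$ pairwise disjoint loops.
\end{thm}

\subsection{Topological lemmas}
For $S\subset W$ put $Z_S:=w^{-1}(S)$. We have $s\geq0$ on $Z$. If $S$ is compact, then $Z_S\cap\{s\leq h\}$ is compact, and it is finite if $S$ is a point. The maps $w$ and $T$ are non-constant morphisms of smooth curves without boundary, so they are open. We regard $\tau_n$ as a function on $Z$ through $w$.

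\begin{lemma}\label{cross}
Let $S\subset\Omega_n$ contain no zero of $H_n$. Then the sets $\{s<\tau_n\}$ and $\{s>\tau_n\}$ are open and closed in $Z_S$.
\end{lemma}

\begin{proof}
Put $f:=T^4g_{n+2}(w)/g_{n-2}(w)$. The two sets are defined by $|f|<1$ and $|f|>1$. In $\mathbb{P}^1$, each of the corresponding open discs has the Gauss point as its only boundary point. Suppose that $f$ maps $z\in Z_S$ to the Gauss point. Then $\lambda\mapsto f(z)$ embeds $L$ isometrically into the completed residue field of $z$. This defines a point of $W_L$ above $w(z)$ at which $H_n$ takes the value $F^\flat(w,T^4)(z)=0$, contrary to the hypothesis.
\end{proof}

\begin{lemma}\label{lift}
Let $S\subset W$ be compact and connected, and let $Q$ be an open and closed subset of $Z_S$ on which $s$ is bounded. Then every connected component of $Q$ maps onto $S$.
\end{lemma}

\begin{proof}
The set $Q$ is compact and $Q\to S$ is open. So every non-empty open and closed subset of $Q$ maps onto $S$. A component is a filtered intersection of such subsets, and we conclude by compactness.
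\end{proof}

\begin{lemma}\label{min}
Let $B\subset\mathcal{D}$ be an open disc with boundary point $b$, and put $\overline B:=B\cup\{b\}$. For every $\sigma$, each connected component of $Z_{\overline B}\cap\{s\leq\sigma\}$ meets $Z_b$.
\end{lemma}

\begin{proof}
Otherwise this compact set has a non-empty open and closed subset $Q$ which is disjoint from $Z_b$. Then $Q$ is compact and open in $\{s\leq\sigma\}$. Since $T$ is open, $T(Q)$ is a non-empty compact open subset of the punctured disc $0<|T|\leq p^\sigma$. This is impossible, because the punctured disc is connected and not compact.
\end{proof}

\subsection{Lowering the slope}
Fix $0<\varepsilon<1/3$, an integer $M\geq(p+2)^{2/\varepsilon}$, and an integer $K$ with $p^K\geq20d_0(M+1)$.

In each interval $[1.001^j,1.001^{j+1})$ with $j$ large, choose an integer $n$ for which $\nu_n$ is minimal. Let $\mathcal{N}$ be the set of these integers. It meets $[A,1.01A]$ for all large $A$, and Theorem \ref{few} gives
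\begin{equation}\label{net}
\sum_{n\in\mathcal{N}}\frac{\nu_n+n^{1/10}}n<\infty.
\end{equation}
For an integer $m$, let $\Xi_m$ be the set of $\xi\in\Xi$ with the following properties.
\begin{itemize}
\item[(a)] The fibre $Z_\xi$ is infinite.
\item[(b)] We have $v(\xi-w_y)\leq2\log_py$ for all $y\in Y$ with $y\geq m$.
\item[(c)] For all $n\in\mathcal{N}$ with $n\geq m$, the disc $D_n(\xi):=D[\xi,\lfloor\log_pn\rfloor-K-1]$ contains no zero of $H_n$ lying in $\Omega_n$, and no $w_y$ with $(n,y)$ exceptional.
\end{itemize}
For a given $y$, condition (b) fails on a set of measure $O(y^{-2})$. For a given $n$, condition (c) fails on a set of measure $O((\nu_n+n^{1/10})/n)$. By \eqref{net} we can fix $m$ such that $\Xi_m$ has measure at least $1/2$. All estimates below are uniform in $\xi\in\Xi_m$.

Fix $\xi\in\Xi_m$. Put $B_y:=D(w_y,\lceil3\log_py\rceil)$ and let $b_y$ be its boundary point. Let $\mathcal{Y}$ be the set of sufficiently large $y\in Y$ with $v(\xi-w_y)\geq\log_py-K$.

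\begin{lemma}\label{disj}
For $y,y'\in\mathcal{Y}$, the segment $[\xi,b_y]$ does not meet $B_{y'}$. If $y\neq y'$, then $\overline{B}_y\cap B_{y'}=\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $y<y'$ and $B_y\cap B_{y'}\neq\emptyset$. Then $v(w_y-w_{y'})>3\log_py$. By (b) we get $v(\xi-w_{y'})=v(\xi-w_y)\leq2\log_py$, hence $\log_py'\leq2\log_py+K$. This contradicts $v(w_y-w_{y'})\leq2+\log_py'$ for large $y$. So the open discs $B_y$ are pairwise disjoint, which gives the second assertion. The first follows, since $W\setminus B_{y'}$ is connected and contains $\xi$ and $b_y$.
\end{proof}

\begin{prop}\label{step}
Let $z\in Z_\xi$ have sufficiently large slope $\sigma:=s(z)$. There are at least $M$ elements $y\in\mathcal{Y}\cap[1.6\sigma,1.7\sigma]$ for which there exist $z_1,z_2\in Z_{b_y}$ and $z'\in Z_\xi$ with the following properties.
\begin{itemize}
\item[(1)] We have $s(z_2)<s(z_1)$ and $\sigma/(p+2)<s(z')<0.92\sigma$.
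\item[(2)] The pairs $\{z,z_1\}$, $\{z_1,z_2\}$ and $\{z_2,z'\}$ are contained in connected subsets of $Z$ lying over $[\xi,b_y]$, $\overline B_y$ and $[\xi,b_y]$ respectively.
\item[(3)] These three subsets lie over $D[\xi,\log_p(2\sigma)-K]$, and $s<2\sigma$ on them.
\end{itemize}
\end{prop}

\begin{proof}
The condition $v(\xi-w_y)\geq\log_p(2\sigma)-K$ defines a residue class of $y$ whose modulus is at most $2d_0\sigma p^{-K}$. So it holds for at least $M$ elements $y\in Y\cap[1.6\sigma,1.7\sigma]$, and these belong to $\mathcal{Y}$. Fix one of them and put $S:=[\xi,b_y]$. Choose $n_1,n_2,n_3\in\mathcal{N}$ with
$$\frac{n_1}{p+1}\in[1.01\sigma,1.03\sigma],\qquad\frac{n_2}{p+1}\in[0.89\sigma,0.91\sigma],\qquad n_3\in[\sigma,1.01\sigma].$$
Since $1.03(p+1)<1.6p$, the pair $(n_1,y)$ is regular, and $n_1'<n_1$. Moreover $y\notin S_{n_3}$.

Let $n$ be one of the $n_j$. As $n\leq2p\sigma$, the set $S\cup B_y$ lies in $D_n(\xi)$. By (c), the discs removed in the definition of $\Omega_n$ which meet $D_n(\xi)$ belong to regular pairs. Their depth is thus at least a constant times $n^{1/10}$. They do not contain $\xi$, by (b), and they do not contain $b_y$. Those centred at $w_{y'}$ with $y'\neq y$ are disjoint from $B_y$, because $v(w_y-w_{y'})\leq\log_py+O(1)$.

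Consequently Lemma \ref{cross} applies to $S$ for $n_1,n_2,n_3$, to $S\cup B_y$ for $n_3$, and to the segment $S':=[b_y,x(w_y,r(n_1,y)-1)]$ for $n_1$. By (b), $\tau_n(x(\xi,r))$ is constant for $r\geq3\log_pn$. Hence \eqref{tau} gives
$$\tau_n=\frac n{p+1}+O(\log\sigma)\quad\text{on }S.$$
For $n=n_3$ this also holds on $B_y$, where $\tau_{n_3}$ is constant.

We now make four moves. First, $z$ lies in $Z_S\cap\{\tau_{n_2}<s<\tau_{n_1}\}$. By Lemma \ref{lift}, its component in this set contains a point $z_1\in Z_{b_y}$. We have $s(z_1)>0.88\sigma$.

Secondly, by Proposition \ref{edge} (3), $\tau_{n_1}$ decreases along $S'$ to the value $\sigma_y+1<0.86\sigma$. By Lemma \ref{lift}, the component of $z_1$ in $Z_{S'}\cap\{s<\tau_{n_1}\}$ contains a point $z_*$ with $s(z_*)<0.86\sigma$.

Thirdly, by Lemma \ref{min}, the component of $z_*$ in $Z_{\overline B_y}\cap\{s\leq0.86\sigma\}$ contains a point $z_2\in Z_{b_y}$.

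Finally, $z_2$ lies in $Z_S\cap\{s<\tau_{n_2}\}$. By Lemma \ref{lift}, its component in this set contains a point $z'\in Z_\xi$, and $s(z')<0.92\sigma$.

The union of these four components is connected, lies over $S\cup B_y$ and contains $z$. By Lemma \ref{cross} we have $s>\tau_{n_3}>\sigma/(p+2)$ on it. This proves (1), and (2) and (3) hold by construction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{loops}]
Let $h$ be large and put $r:=\lfloor(1-2\varepsilon)\log_ph\rfloor$. We claim that, for every $\xi\in\Xi_m$, the open set
$$\mathcal{U}:=Z_{D(\xi,r)}\cap\{s<h\}$$
contains a loop. Since $\Xi_m$ has measure at least $1/2$, there are at least $p^{r-r_0}/2\geq h^{1-3\varepsilon}$ pairwise disjoint discs $D(\xi,r)$ with $\xi\in\Xi_m$. As $\varepsilon$ is arbitrary, the claim implies the theorem.

Suppose that $\mathcal{U}$ contains no loop. The space $\mathcal{U}$ is Hausdorff and locally arcwise connected. So two points $z,z'$ of the same component are joined by a unique arc $[z,z']$, and every connected subset of $\mathcal{U}$ which contains them contains this arc.

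For $y\in\mathcal{Y}$, the finite set $Z_{b_y}\cap\mathcal{U}$ cuts $[z,z']$ into finitely many pieces. Let $\delta_y(z,z')$ be the sum of the increments of $s$ along the pieces which lie over $B_y$. Since three points span a tripod, we have
$$\delta_y(z,z'')=\delta_y(z,z')+\delta_y(z',z'').$$
Let $z'$ be obtained from $z$ and $y$ by Proposition \ref{step}, and suppose that the three connected sets of that proposition lie in $\mathcal{U}$. Then Lemma \ref{disj} gives
\begin{equation}\label{sign}
\delta_y(z,z')=s(z_2)-s(z_1)<0,\qquad\delta_{y'}(z,z')=0\quad(y'\in\mathcal{Y},\ y'\neq y).
\end{equation}

By (a), the slopes on $Z_\xi$ are unbounded. Applying Proposition \ref{step} repeatedly to a point of very large slope, we find $z^{(0)}\in Z_\xi$ with
$$\frac h{2(p+2)}\leq s(z^{(0)})\leq\frac h2.$$
Put $l:=\lfloor\varepsilon\log h/\log(p+2)\rfloor$. Starting from $z^{(0)}$, apply the proposition $l$ times, with $M$ choices of $y$ at each step. We obtain $M^l$ distinct sequences $(y_1,\dots,y_l)$, each with an end point $z^{(l)}\in Z_\xi$. The intermediate points of $Z_\xi$ have slopes between $h^{1-\varepsilon}/(2(p+2))$ and $h/2$. So, by (3), all the connected sets used lie in $\mathcal{U}$.

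Since $1.7\cdot0.92<1.6$, each sequence is strictly decreasing. By \eqref{sign},
$$\{y_1,\dots,y_l\}=\{y\in\mathcal{Y}\mid\delta_y(z^{(0)},z^{(l)})\neq0\}.$$
Thus the end point determines the sequence. Hence $Z_\xi$ has at least $M^l\geq h^2/M$ points of slope less than $h$.

On the other hand, $u(\xi,2h)\geq-O(h^2)$ by \eqref{hodge}. By \eqref{u}, $F(\xi,T)$ therefore has $O(h)$ zeros of slope less than $h$. The curve $Z$ is finite, of some degree $e$, over the normalization of its image in $W\times\Gm$. So at most $e\mu$ points of $Z_\xi$ lie above a zero of multiplicity $\mu$. Thus $Z_\xi$ has $O(h)$ points of slope less than $h$. This is a contradiction for large $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $y_0$ such that $C$ lies over $W$. Let $F$ be the series of Proposition \ref{exist} for a multiple $N'\geq5$ of $N$ which is prime to $p$. The tame nebentypus $\chi$ is constant on $Z$. Let $\alpha$ be the $U_p$-eigenvalue on $Z$ and put $T:=\chi(p)^{1/2}\alpha^{-1}$. Then $(w,T):Z\to W\times\Gm$ is finite, and $s$ is the usual slope.

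The component $C$ is finite and surjective over a Fredholm hypersurface. Since $C$ has infinite degree, the series which defines this hypersurface is not a polynomial. So the fibres of $C$ are infinite outside a countable set of weights (see \cite[\S2]{HN17}). The irreducible components of $C_{\Cp}$ are finite in number and conjugate under the Galois group of $\Q_p$ by \cite{Con99}. As $\Xi\subset W(\Q_p)$, the fibre $Z_\xi$ is infinite for all but countably many $\xi\in\Xi$.

Take a point of positive slope in such a fibre, and an affinoid neighbourhood of it on which the slope is constant. Since $w$ is open, this neighbourhood has points above $w_y$ for infinitely many $y\in Y$. For large $y$ their slope lies strictly between $0$ and $y$. By Coleman's classicality theorem \cite{Col97} they are classical of level $\Gamma_1(N)\cap\Gamma_0(p)$. They are cuspidal, since Eisenstein series of this level have slope $0$ or $y$. By Proposition \ref{exist}, $F(w,T)$ vanishes at these infinitely many points of an affinoid. Hence it vanishes on $Z$, and Theorem \ref{loops} applies.
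\end{proof}

\section{Appendix: Explicit calculations with the ghost polynomials}
We prove here the two lemmas used in \S3.

\begin{lemma}\label{sum}
There is a function $\omega(r)\geq r_0/d_0$ of $r\geq r_0$, with $\omega(r)=p/(p-1)^2+O(p^{-r})$, which has the following property. If $f$ is a real function with compact support in $(2,\infty)$ and total variation $V$, and if $a\in\Xi$, then
$$\sum_{y\in Y}f(y)\,v_{x(a,r)}(w-w_y)=\omega(r)\int f(y)\,dy+O(rV).$$
For $f=m_n$ the error term can be replaced by $O(p^r)$.
\end{lemma}

\begin{proof}
The left side equals
$$r_0\sum_{y\in Y}f(y)+\int_0^{r-r_0}\ \sum_{y:\,v(w_y-a)>r_0+l}f(y)\ dl,$$
and the inner sum runs over a residue class modulo $d_0p^{\lfloor l\rfloor+1}$. The sum of $f$ over a class modulo $\delta$ is $\delta^{-1}\int f+O(V)$. For $f=m_n$ it is $\delta^{-1}\int f+O(\delta)$, since the trapezoidal rule is exact on all but at most three intervals. So we may take
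$$\omega(r):=d_0^{-1}\Bigl(r_0+\int_0^{r-r_0}p^{-\lfloor l\rfloor-1}dl\Bigr).$$
Its limit is $d_0^{-1}(r_0+1/(p-1))$, which equals $p/(p-1)^2$ both for odd $p$ and for $p=2$.
\end{proof}

The next lemma is the version of the ghost duality of \cite{LTXZ22} which fits our exponents. The periodic term for $p=2$ is the reason for the step $4$ in the definition of $\tau_n$.

\begin{lemma}\label{dual}
Let $y\in Y$ be large, let $y\leq n\leq py$ and put $n':=(p+1)y-n$. At every point $x(w_y,r)$ with $r\geq R(y)$ we have
$$G_{n'}-G_n=(n'-n)\sigma_y+\pi_y(n),$$
where $\pi_y(n)$ is bounded by an absolute constant and depends only on $y$ and on $n$ modulo $4$.
\end{lemma}

\begin{proof}
Write $n=y+a$ and $n'=y+b$, so that $a,b\geq0$ and $a+b=(p-1)y$. For real $z$ we have
$$2m_n(y+z)=|a-z|+|b+pz|-|a-b-(p+1)z|,$$
and the same formula holds for $m_{n'}$ with $a$ and $b$ exchanged. Hence
$$2\bigl(m_{n'}(y-z)-m_n(y+z)\bigr)=|b+z|-|b+pz|-|a-z|+|a-pz|.$$
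This vanishes for $z=0$. For the other $z\in d_0\Z$ which contribute to $G_n$ or $G_{n'}$, the valuation of $w-w_{y+z}$ at our point is $v(qz)$. Adding the terms for $z$ and $-z$, we obtain $G_{n'}-G_n=\Phi(b)-\Phi(a)$, where
$$\Phi(a):=\sum_{z\in d_0\Z_{>0}}v(qz)\bigl((a-z)_+-(a-pz)_+\bigr)$$
and $x_+:=\max(x,0)$. For $a\geq0$ put
$$\Phi_\delta(a):=\sum_{j\geq1}(a-j\delta)_+=\frac{a^2}{2\delta}-\frac a2+\frac\delta2\Bigl\{\frac a\delta\Bigr\}\Bigl(1-\Bigl\{\frac a\delta\Bigr\}\Bigr),$$
where $\{\cdot\}$ is the fractional part. The coefficient of $(a-z)_+$ in $\Phi$ is $1$ if $pd_0\mid z$, and $r_0$ otherwise.

If $p$ is odd, then $\Phi=\Phi_{p-1}$. Since $b\equiv-a$ modulo $p-1$, the periodic terms cancel, and $\Phi(b)-\Phi(a)=(b-a)(y-1)/2$.

If $p=2$, then $\Phi(a)=3\Phi_2(a)-2\Phi_4(a)=a^2/2-a/2+P(a)$, where $P$ has period $4$. Since $a+b=y$, we get $\Phi(b)-\Phi(a)=(b-a)(y-1)/2+P(b)-P(a)$.
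\end{proof}

\end{document}
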